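\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathrm{ex}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\title{Counting progression-free sets and subdivision-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Balogh, Liu, and Sharifzadeh, and then Ferber, McKinley, and Samotij, showed that the sets or graphs avoiding a given configuration can sometimes be counted although the corresponding extremal function is unknown. Their method loses a constant factor in the exponent, and it needs the extremal function to exceed the probabilistic deletion bound by a power of $n$. We make progress on both points.

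First, we answer a question of Cameron and Erd\H{o}s for almost all $n$: for every $k\ge3$, the number of subsets of $[n]$ with no $k$-term arithmetic progression is $2^{(1+o(1))r_k(n)}$ along a set of $n$ of logarithmic density one. The same holds for every homothetic pattern of at least three points in $\ZZ^d$. Second, we improve by a power of $n$ the deletion bound for the extremal number of every subdivided complete graph. This confirms a conjecture of Ferber, McKinley, and Samotij for these graphs.
\end{abstract}

\maketitle

\section{Introduction}

For a graph $H$, let $\ex(n,H)$ be the largest number of edges in an $H$-free graph with vertex set $[n]=\{1,\dotsc,n\}$, and let $\cF_n(H)$ be the family of all $H$-free graphs on $[n]$. Taking subgraphs of an extremal graph shows that $|\cF_n(H)|\ge 2^{\ex(n,H)}$, and one would like to know how close this is to the truth. Erd\H{o}s, Frankl, and R\"odl~\cite{EFR} proved that the exponent is asymptotically correct when $H$ is not bipartite. Bipartite graphs behave less uniformly. For the $4$-cycle, the exponent was found up to a constant factor by Kleitman and Winston~\cite{KW}, and only very recently did Yang~\cite{Yang} show that it is $(1+o(1))\ex(n,C_4)$. For the $6$-cycle, Morris and Saxton~\cite{MS} proved that the analogous statement is false.

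In each of these cases the order of magnitude of $\ex(n,H)$ is known. Our subject is enumeration when it is not. The best known problem of this kind concerns the integers. Let $r_k(n)$ be the largest size of a subset of $[n]$ with no $k$-term arithmetic progression, and let $f_k(n)$ be the number of such subsets, so that $f_k(n)\ge 2^{r_k(n)}$. Cameron and Erd\H{o}s~\cite{CE} asked the following.

\begin{question}\label{q:CE}
Is it true that $f_k(n)=2^{(1+o(1))r_k(n)}$ for every $k\ge3$?
\end{question}

Balogh, Liu, and Sharifzadeh~\cite{BLS} proved that $f_k(n)=2^{O(r_k(n))}$ for infinitely many $n$. The strongest results that we know of are due to Morris, Ortega, and Ru\'e~\cite{MOR}. They extended this bound to all $n$ and, for $k\ge5$, obtained the exponent $(1+o(1))r_k(n)$ for infinitely many $n$. Our main result gives the sharp exponent for every $k$, including $k=3$ and $k=4$, and for almost all $n$.

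\begin{thm}\label{thm:AP}
For every $k\ge3$ and $\eps>0$, we have
\[
  f_k(n)\le 2^{(1+\eps)r_k(n)}
\]
for all $n$ outside a set $E$ that satisfies
\begin{equation}\label{eq:exceptional}
  \sum_{n\in E,\ n\le N}\frac1n=O\bigl(\sqrt{\log N}\,\log\log N\bigr).
\end{equation}
In particular, $E$ has logarithmic density zero.
\end{thm}

The proof uses little about progressions. Let $k\ge2$, and call a family $\cP$ of $k$-element subsets of $\ZZ^d$ \emph{invariant} if $a+uP\in\cP$ whenever $P\in\cP$, $a\in\ZZ^d$, and $u$ is a positive integer. A set is \emph{$\cP$-free} if it contains no member of $\cP$. We write $r_\cP(n)$ for the largest size of a $\cP$-free subset of $[n]^d$.

\begin{thm}\label{thm:general}
Let $\cP$ be an invariant family and suppose that, for some constant $C$ and all $n$,
\begin{equation}\label{eq:Behrend}
  r_\cP(n)\ge n^d\exp\bigl(-C\sqrt{\log n}\bigr).
\end{equation}
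For every $\eps>0$ there is a set $E$ satisfying~\eqref{eq:exceptional} such that the following hold for $n\notin E$.
\begin{enumerate}
\item There are at most $2^{(1+\eps)r_\cP(n)}$ subsets of $[n]^d$ that are $\cP$-free.
\item All but a proportion $o(1)$ of them have size between $(\frac12-\eps)r_\cP(n)$ and $(\frac12+\eps)r_\cP(n)$.
\end{enumerate}
\end{thm}

Behrend's construction~\cite{Behrend} gives~\eqref{eq:Behrend} for progressions. It also gives~\eqref{eq:Behrend} for the family of all sets $a+uX$, where $X\subseteq\ZZ^d$ is any fixed finite set of at least three points. Thus Theorem~\ref{thm:general} covers corners and all the other patterns of this kind in the multidimensional Szemer\'edi theorem.

We now return to graphs. Inspired by~\cite{BLS}, Ferber, McKinley, and Samotij~\cite{FMS} found a counting theorem for general $H$. Define
\[
  m_2(H)=\max\left\{\frac{e_F-1}{v_F-2}\colon F\subseteq H,\ v_F\ge3\right\}.
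\]
Deleting an edge from each copy of $H$ in a random graph gives $\ex(n,H)=\Omega(n^{2-1/m_2(H)})$. It is proved in~\cite[Theorem~5]{FMS} that if this bound can be improved by a power of $n$, then $|\cF_n(H)|\le 2^{C\ex(n,H)}$ for some constant $C$ and infinitely many $n$. The authors of~\cite{FMS} expected that such an improvement is always possible.

\begin{conj}[{\cite[Conjecture~14]{FMS}}]\label{conj:sep}
If $H$ contains a cycle, then $\ex(n,H)=\Omega(n^{2-1/m_2(H)+\eps})$ for some $\eps>0$.
\end{conj}

The conjecture holds for even cycles~\cite{LPS,LUW}, for the cube, and for some complete bipartite graphs; see~\cite{FMS}. It also holds for strictly $2$-balanced graphs that violate Sidorenko's inequality~\cite{CLS}. For general $H$, only the logarithmic improvement of Bohman and Keevash~\cite{BK} is known.

A natural test case is the graph $K_t'$ obtained from $K_t$ by replacing each edge with a path of length two. Answering a question of Erd\H{o}s, Conlon and Lee~\cite{CL} showed that its extremal number is polynomially smaller than $n^{3/2}$. We have
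\begin{equation}\label{eq:known}
  c_t\, n^{\frac32-\frac{t-3/2}{t^2-t-1}}\le \ex(n,K_t')\le C_t\, n^{\frac32-\frac1{4t-6}},
\end{equation}
where the upper bound is Janzer's~\cite{Janzer} and the lower bound is the deletion bound. For $t\le5$, graphs with no $6$-cycle give the better exponent $4/3$. For $t\ge6$, we know of no earlier improvement of the lower exponent.

\begin{thm}\label{thm:subdivision}
For every $t\ge4$ there is a $c>0$ such that, for all $n\ge2$,
\[
  \ex(n,K_t')\ge c\, n^{\frac32-\frac{t-3/2}{t^2-t-1}+\frac1{t^6}}.
\]
\end{thm}

\begin{cor}\label{cor:subdivision}
Conjecture~\ref{conj:sep} holds for $K_t'$ for every $t\ge3$. Consequently, there is a constant $C=C(t)$ such that $|\cF_n(K_t')|\le 2^{C\ex(n,K_t')}$ for infinitely many $n$.
\end{cor}

We do not answer Question~\ref{q:CE} for every $n$, and we do not prove Conjecture~\ref{conj:sep} for every $H$. The remaining obstacles are described in Section~\ref{sec:remarks}.

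Section~\ref{sec:discussion} outlines the two arguments and their origins. Sections~\ref{sec:containers} and~\ref{sec:supersaturation} contain the container and supersaturation statements from which Theorems~\ref{thm:AP} and~\ref{thm:general} are deduced in Section~\ref{sec:counting}. Sections~\ref{sec:rank} and~\ref{sec:construction}, which can be read on their own, prove Theorem~\ref{thm:subdivision} and Corollary~\ref{cor:subdivision}. Logarithms are natural throughout.

\section{Discussion}\label{sec:discussion}

The container method~\cite{BMS,ST} reduces counting to supersaturation. To get the constant $1$ in the exponent, one must show that a set only $1+\eps$ times larger than an extremal one contains many well-spread forbidden configurations. When the extremal function is unknown, the natural way to do this is to compare it with itself at a smaller scale, as in the averaging argument of Varnavides~\cite{Var}. This is the approach of~\cite{BLS} and~\cite{FMS}. Its cost is the change in the extremal density between the two scales, so the scales should be as close as possible.

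We pass to the smaller scale by splitting $[n]^d$ into residue classes modulo a prime $p$. Progressions of prime difference already appear in~\cite{BLS}. What matters here is that the classes partition the ground set, so that no density is lost, and that two given points are congruent modulo very few primes. It is therefore enough to take $p$ polylogarithmic in $n$ when the set is close to extremal size. As in~\cite{FMS,MS}, we build the family of configurations in stages and avoid the pairs that are already in use. We add a whole matching at each stage, which bounds the degrees automatically. Finally, a covering argument shows that, for almost all $n$, the extremal density hardly changes when $n$ is divided by a power of $\log n$.

The graph in Theorem~\ref{thm:subdivision} is the incidence graph between the points of $\FF_q^d$ and the cosets of many random subspaces. It has about as many copies of $K_t'$ as a random graph of the same density. However, the dilations about a point fix every edge at that point. Copies through an edge therefore come in groups of $q-1$, and a group can be destroyed for the price of a single copy. The idea of beating the deletion bound by making copies cluster is due to Gunderson, R\"odl, and Sidorenko~\cite{GRS} and to Conlon, Pohoata, and Zakharov~\cite{CPZ}, who used it for the Erd\H{o}s box problem.

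The difficulty is that the linear structure also creates copies whose points are affinely dependent. We control these with two rank inequalities. The first is proved by a trace estimate over $\CC$, in the spirit of the rank bounds of Barak, Dvir, Wigderson, and Yehudayoff~\cite{BDWY}, and it is false in characteristic two.

\section{A container lemma}\label{sec:containers}

For a $k$-uniform hypergraph $\cH$, let $\Delta_\ell(\cH)$ be the largest number of edges containing a given set of $\ell$ vertices. We call $\cH$ \emph{linear} if $\Delta_2(\cH)\le1$. We use the following result of Balogh, Morris, and Samotij.

\begin{proposition}[{\cite[Proposition~3.1]{BMS}}]\label{prop:BMS}
For all $k$ and $K$ there is a $\beta\in(0,1)$ with the following property. Let $\tau\in(0,1)$ and let $\cH$ be a nonempty $k$-uniform hypergraph such that
\[
  \Delta_\ell(\cH)\le K\tau^{\ell-1}\frac{e(\cH)}{v(\cH)}\qquad\text{for all }\ell\in[k].
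\]
Then there are a family $\mathcal S$ of sets of at most $k\tau v(\cH)$ vertices and, for each $S\in\mathcal S$, a set $f(S)$ of at most $(1-\beta)v(\cH)$ vertices, such that every independent set of $\cH$ lies in $S\cup f(S)$ for some $S\in\mathcal S$.
\end{proposition}

The next lemma iterates this. It is a variant of~\cite[Lemma~12]{FMS} in which the number of containers is kept negligible.

\begin{lemma}\label{lem:iterate}
For every $k\ge2$ and $\eps\in(0,1]$ there is a $\lambda>1$ with the following property. Let $\cH$ be a $k$-uniform hypergraph and let $M>0$. Suppose that for every $A\subseteq V(\cH)$ with $\kappa:=|A|/M\ge1+\eps$, the hypergraph $\cH[A]$ has a linear subhypergraph $\cH_A$ satisfying
\begin{equation}\label{eq:HA}
  \Delta_1(\cH_A)\le D\quad\text{and}\quad e(\cH_A)\ge\frac{\eps D|A|}{10k},
  \qquad\text{where } D=\bigl\lceil(\lambda\kappa^3)^{k-1}\bigr\rceil.
\end{equation}
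Then there is a family $\cC$ of at most $2^{\eps M}$ sets, each of size at most $(1+\eps)M$, such that every independent set of $\cH$ lies in a member of $\cC$.
\end{lemma}

\begin{proof}
Let $\beta$ be given by Proposition~\ref{prop:BMS} with $K=10k/\eps$. Choose $\lambda$ so large that
\[
  \frac k\lambda\le\frac\beta2\qquad\text{and}\qquad \frac4\beta\Bigl(\frac k\lambda\Bigr)^{2/3}\le\eps\log2 .
\]
Let $A$ and $\kappa$ be as in the statement, regard $A$ as the vertex set of $\cH_A$, and put $\tau=1/(\lambda\kappa^3)$. Then $Ke(\cH_A)/|A|\ge D\ge\Delta_1(\cH_A)$, and for $2\le\ell\le k$ we have $\tau^{\ell-1}D\ge1\ge\Delta_\ell(\cH_A)$. So Proposition~\ref{prop:BMS} applies to $\cH_A$. It yields a family $\cC_A$ of subsets of $A$, each of size at most $(1-\beta/2)|A|$, such that every independent set of $\cH[A]$ lies in one of them. Since $x\log(e/x)\le2x^{2/3}$ for $0<x\le1$,
\begin{equation}\label{eq:children}
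  \log|\cC_A|\le k\tau|A|\log\frac e{k\tau}\le 2\Bigl(\frac k\lambda\Bigr)^{2/3}\frac M\kappa .
\end{equation}

Build a tree with root $V(\cH)$ in which each node $A$ with $|A|\ge(1+\eps)M$ has the members of $\cC_A$ as its children, and let $\cC$ be the family of leaves. Every independent set lies in a leaf, and every leaf has fewer than $(1+\eps)M$ elements.

Along a path from the root to a leaf, $\kappa$ is multiplied by at most $1-\beta/2$ at each step, and it exceeds $1$ at every node but the last. The sum of $1/\kappa$ over the internal nodes of the path is therefore at most $2/\beta$. Descend from the root by choosing a uniformly random child at each step. By~\eqref{eq:children}, any given leaf is reached with probability at least $\exp(-4(k/\lambda)^{2/3}M/\beta)\ge2^{-\eps M}$. Hence there are at most $2^{\eps M}$ leaves.
\end{proof}

\section{Supersaturation}\label{sec:supersaturation}

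In this section and the next, $\cP$ is an invariant family of $k$-element subsets of $\ZZ^d$, and
\[
  r(n)=r_\cP(n),\qquad \delta(n)=\frac{r(n)}{n^d},\qquad \gamma=\frac1{6k}.
\]
The following statement is a counterpart of~\cite[Theorem~13]{FMS} in which no constant factor is lost.

\begin{thm}\label{thm:technical}
For every $\eps\in(0,1]$ there is an $n_0=n_0(\eps,k,d)$ with the following property. Suppose that $n\ge n_0$ and that $\rho>0$ satisfies
\begin{equation}\label{eq:growth}
  \delta(m)\le\rho\cdot\max\left\{1,\Bigl(\frac n{m\log^2n}\Bigr)^{\gamma}\right\}\qquad\text{for all }m\in[n].
\end{equation}
Let $M=\rho n^d$. Then there is a family of at most $2^{\eps M}$ sets, each of size at most $(1+\eps)M$, such that every $\cP$-free subset of $[n]^d$ lies in one of them.
\end{thm}

\begin{proof}
Let $\cH$ be the hypergraph formed by the members of $\cP$ inside $[n]^d$, and let $\lambda$ be given by Lemma~\ref{lem:iterate}. Fix $A\subseteq[n]^d$ with $\kappa=|A|/M\ge1+\eps$, and define $D$ as in~\eqref{eq:HA}. It suffices to construct $\cH_A$. Put
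\[
  L=\kappa^{3k}(\log n)^{3/2},
\]
and let $Q$ be the set of primes in $(L,2L]$. As $n$ is large, $|Q|\ge L/(3\log L)$. Since $\delta(1)=1$, the case $m=1$ of~\eqref{eq:growth} gives $\kappa\le1/\rho\le n^\gamma$. Hence $L\le\sqrt n(\log n)^{3/2}$.

Say that an edge of $\cH$ is a \emph{$p$-edge} if all its points are congruent modulo $p$. We first show that, for every $p\in Q$,
\begin{equation}\label{eq:p-free}
  |S|\le(1-\eps/5)|A|\qquad\text{whenever }S\subseteq[n]^d\text{ contains no $p$-edge}.
\end{equation}
Let $m=\lceil n/p\rceil$. The part of $[n]^d$ in any one residue class lies in a set $a+p[m]^d$, and by invariance $S$ has at most $r(m)$ points there. Thus $|S|\le p^dr(m)\le(n+p)^d\delta(m)$. We have $n/(m\log^2n)\le 2L/\log^2n\le\kappa^{3k}$, so~\eqref{eq:growth} gives $\delta(m)\le\rho\sqrt\kappa$. It follows that
\[
  |S|\le\Bigl(1+\frac{2L}n\Bigr)^d\sqrt\kappa\, M=\Bigl(1+\frac{2L}n\Bigr)^d\frac{|A|}{\sqrt\kappa}.
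\]
Now $1/\sqrt\kappa\le(1+\eps)^{-1/2}\le1-\eps/4$ and $L=o(n)$, which proves~\eqref{eq:p-free}.

We construct $\cH_A$ in $D$ rounds. Each round adds a matching that covers at least $\eps|A|/10$ points of $A$, and keeps the hypergraph linear. This gives~\eqref{eq:HA}.

Consider one round, and call a pair of points \emph{used} if it lies in an edge chosen earlier. All degrees are at most $D$, so there are at most $kD|A|/2$ used pairs. Two distinct points of $[n]^d$ differ by a nonzero integer of absolute value less than $n$ in some coordinate. They are therefore congruent modulo at most $\log n/\log L$ primes from $Q$. By averaging, there is a $p\in Q$ for which the number of used pairs that are congruent modulo $p$ is at most
\[
  \frac{kD|A|}2\cdot\frac{\log n}{|Q|\log L}\le\frac{3kD|A|\log n}{2L}\le\frac{3k\lambda^{k-1}}{\sqrt{\log n}}\,|A|\le\frac{\eps|A|}{10}.
\]
Remove one point of each such pair from $A$, and call the remaining set $A'$. Take a maximal family of disjoint $p$-edges inside $A'$. The uncovered part of $A'$ contains no $p$-edge, so by~\eqref{eq:p-free} the family covers at least
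\[
  |A'|-(1-\eps/5)|A|\ge\eps|A|/10
\]
points. No $p$-edge inside $A'$ contains a used pair. Hence the edges of this family are new, and adding them keeps the hypergraph linear.
\end{proof}

\section{Proofs of Theorems~\ref{thm:AP} and~\ref{thm:general}}\label{sec:counting}

It remains to show that~\eqref{eq:growth} usually holds with $\rho$ close to $\delta(n)$.

\begin{lemma}\label{lem:good}
Assume~\eqref{eq:Behrend} and let $\eps\in(0,1]$. There is a set $E$ satisfying~\eqref{eq:exceptional} such that, for every $n\notin E$, condition~\eqref{eq:growth} holds with $\rho=e^{2\eps}\delta(n)$.
\end{lemma}

\begin{proof}
For $x\ge0$, let
\[
  g(x)=-\log\sup\{\delta(m)\colon m\ge e^x\}.
\]
This function is nondecreasing, and $0\le g(x)\le C\sqrt{x+1}$ by~\eqref{eq:Behrend}. Given a large $n$, write $x=\log n$ and $h=\log\log n$. Call $n$ \emph{good} if
\begin{equation}\label{eq:good}
  g(x+h)-g(x-z)\le\eps+\gamma\max\{0,z-2h\}\qquad\text{for all }z\in[0,x].
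\end{equation}
Let $E$ consist of all $n$ below a sufficiently large constant, together with all larger $n$ that are not good.

Suppose that $n\notin E$. If $m\ge n\log n$, then covering $[m]^d$ with $\lceil m/n\rceil^d$ translates of $[n]^d$ shows that $\delta(m)\le(1+1/\log n)^d\delta(n)\le e^\eps\delta(n)$. Thus $e^{-g(x+h)}\le e^\eps\delta(n)$. For $m\in[n]$, applying~\eqref{eq:good} with $z=\log(n/m)$ gives
\[
  \delta(m)\le e^{-g(x-z)}\le e^{2\eps}\delta(n)\max\bigl\{1,e^{\gamma(z-2h)}\bigr\},
\]
which is~\eqref{eq:growth}.

Now suppose that $n\le N$ is large and not good. Since $g$ is nondecreasing, \eqref{eq:good} fails for some $z\ge2h$. The interval $I_n=[x-z,x+h]$ contains $\log n$, lies in $[0,2\log N]$, and has length $z+h\ge1$. As $\gamma\ge\eps/(3h)$, the increase of $g$ across it exceeds
\[
  \eps+\gamma(z-2h)\ge\frac{\eps(z+h)}{3h}\ge\frac{\eps|I_n|}{3\log\log N}.
\]
Choosing intervals greedily in order of decreasing length, we find a family $\mathcal I$ of pairwise disjoint intervals $I_n$ whose concentric triples cover all the $I_n$. The increases of $g$ across the members of $\mathcal I$ add up to at most $g(2\log N)$. For any interval $J$, the sum of $1/n$ over all $n$ with $\log n\in J$ is at most $|J|+1$. Hence
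\[
  \sum_{n\in E,\ n\le N}\frac1n\le O(1)+4\sum_{I\in\mathcal I}|I|\le O(1)+\frac{12\log\log N}{\eps}\,g(2\log N),
\]
and~\eqref{eq:exceptional} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $\eps\le1/2$. Let $\xi=\eps^2/20$ and write $r=r(n)$. Apply Lemma~\ref{lem:good} and Theorem~\ref{thm:technical} with a sufficiently small constant in place of $\eps$. For all $n$ outside a set satisfying~\eqref{eq:exceptional}, we obtain at most $2^{\xi r}$ sets of size at most $(1+\xi)r$ such that every $\cP$-free subset of $[n]^d$ lies in one of them. So there are at most $2^{(1+2\xi)r}$ such subsets, which proves~(1).

For~(2), pad each of these sets with dummy elements to size $\lfloor(1+\xi)r\rfloor$. By Hoeffding's inequality, the proportion of its subsets whose size differs from $r/2$ by more than $\eps r$ is at most $2\exp(-\eps^2r/4)$. The number of $\cP$-free sets of such sizes is thus at most $2^{(1+2\xi)r+1}\exp(-\eps^2r/4)=o(2^r)$. Since there are at least $2^r$ sets that are $\cP$-free, this proves~(2).
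\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AP}]
The $k$-term progressions form an invariant family. A set with no $3$-term progression has no $k$-term progression, so Behrend's theorem~\cite{Behrend} gives~\eqref{eq:Behrend}, and Theorem~\ref{thm:general} applies.
\end{proof}

We also verify~\eqref{eq:Behrend} for the family of all sets $a+uX$, where $X\subseteq\ZZ^d$ and $|X|\ge3$. Choose a linear map $\phi\colon\ZZ^d\to\ZZ$ that takes three distinct values $b_1<b_2<b_3$ on $X$. It maps $[n]^d$ into an interval of length $O(n)$. Behrend's construction (see~\cite{Ruzsa}) gives a subset $B$ of this interval, of density $\exp(-O(\sqrt{\log n}))$, in which the equation $(b_3-b_2)y_1+(b_2-b_1)y_3=(b_3-b_1)y_2$ has only constant solutions. The preimage under $\phi$ of any translate of $B$ contains no set $a+uX$. By averaging, one of these preimages has density $\exp(-O(\sqrt{\log n}))$ in $[n]^d$.

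\section{Two rank inequalities}\label{sec:rank}

The \emph{rank} of a collection of points in a vector space is the dimension of its affine span. From now on, $t\ge4$ and $b=\binom t2$. The graph $K_t'$ has $t$ branch vertices and $b$ subdividing vertices. We need one inequality for each of these two classes.

\begin{lemma}\label{lem:trace}
For all $t$ and $d$, the following holds for every sufficiently large prime $q$. Let $x_1,\dotsc,x_t\in\FF_q^d$ have rank $R$, and let $M_1,\dotsc,M_c$ be a partition of the edges of $K_t$ into matchings. Let $r_j$ be the dimension of the span of $\{x_u-x_v\colon uv\in M_j\}$. Then
\[
  \sum_{j=1}^c r_j\ge\frac{tR}2.
\]
\end{lemma}

\begin{proof}
There are finitely many choices for the partition and for the numbers $R,r_1,\dotsc,r_c$. For each choice, the existence of points with these ranks is a first-order statement about the field. If it holds in $\FF_q$ for infinitely many primes $q$, then by compactness it holds in a field of characteristic zero. The subfield generated by the coordinates of the points embeds in $\CC$, and ranks are preserved. It therefore suffices to prove the inequality for points in $\CC^d$.

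Let $\mathbf e_1,\dotsc,\mathbf e_t$ be the standard basis of $\CC^t$, and let $U$ be the subspace of vectors with coordinate sum zero. Define $\phi\colon U\to\CC^d$ by $\phi(\sum_u a_u\mathbf e_u)=\sum_ua_ux_u$. Let $P$ be the orthogonal projection of $U$ onto the orthogonal complement of $\ker\phi$. Then $\tr P=R$.

Let $P_j$ be the orthogonal projection of $U$ onto the span of $\{\mathbf e_u-\mathbf e_v\colon uv\in M_j\}$. Since $P$ and $\phi$ have the same kernel, $PP_j$ has rank $r_j$. The operator $PP_jP$ is positive semidefinite, has norm at most $1$, and has rank at most $r_j$. Hence $\tr(PP_jP)\le r_j$.

Because $M_j$ is a matching, the vectors $(\mathbf e_u-\mathbf e_v)/\sqrt2$ with $uv\in M_j$ are orthonormal. Therefore
\[
  \sum_jP_j=\frac12\sum_{u<v}(\mathbf e_u-\mathbf e_v)(\mathbf e_u-\mathbf e_v)^*,
\]
and the right-hand side acts on $U$ as multiplication by $t/2$. It follows that $\sum_jr_j\ge\sum_j\tr(PP_jP)=tR/2$.
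\end{proof}

The restriction on $q$ is needed. If the $x_u$ are all the points of $\FF_2^R$, then $K_t$ splits into $t-1$ matchings with $r_j=1$.

\begin{lemma}\label{lem:stars}
Let $(x_{uv})$ be distinct points of a vector space over a field $\FF$, indexed by the edges of $K_t$. Suppose that they have rank $b-1-\Delta$ and that, for each vertex $u$, the $t-1$ points $x_{uv}$ with $v\ne u$ have rank $t-2-\nu_u$. Then
\[
  \Delta\ge\frac{t+2}{2t}\sum_{u=1}^t\nu_u.
\]
\end{lemma}

\begin{proof}
Let $Z\subseteq\FF^{E(K_t)}$ be the space of affine dependencies among the points, and let $Z_u$ consist of those supported on the edges at $u$. Then $\dim Z=\Delta$ and $\dim Z_u=\nu_u$. For a set $S$ of edges at $u$, let $g_u(S)$ be the dimension of the space of dependencies supported on $S$.

Order the vertices of $K_t$, and let $S_u$ be the set of edges joining $u$ to earlier vertices. A vector of $Z_u$ that also lies in the sum of the earlier spaces $Z_v$ is supported on $S_u$. Hence
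\begin{equation}\label{eq:order}
  \Delta\ge\dim\sum_uZ_u\ge\sum_u\bigl(\nu_u-g_u(S_u)\bigr).
\end{equation}
Now choose the order uniformly at random. Then $|S_u|$ is uniform on $\{0,\dotsc,t-1\}$ and, given its size, $S_u$ is a uniformly random set of edges at $u$.

Fix $u$, and let $G(j)$ be the average of $g_u(S)$ over all sets $S$ of $j$ edges at $u$. The difference $G(j)-G(j-1)$ is the probability that, in a random ordering of the $t-1$ points at $u$, the $j$th lies in the affine span of its predecessors. This probability is nondecreasing in $j$, so $G$ is convex. The points are distinct, so $G(0)=G(1)=G(2)=0$, while $G(t-1)=\nu_u$. Thus $G(j)\le\nu_u(j-2)/(t-3)$ for $2\le j\le t-1$, and
\[
  \mathbb E\,g_u(S_u)=\frac1t\sum_{j=0}^{t-1}G(j)\le\frac{t-2}{2t}\,\nu_u .
\]
Taking expectations in~\eqref{eq:order} completes the proof.
\end{proof}

\section{Proofs of Theorem~\ref{thm:subdivision} and Corollary~\ref{cor:subdivision}}\label{sec:construction}

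\begin{proof}[Proof of Theorem~\ref{thm:subdivision}]
We begin by choosing two dimensions. The integers $2b-1$ and $b-t+1=\binom{t-1}2$ are coprime, because a common divisor divides both $2t-3$ and $4(2b-1)=(2t-3)(2t+1)-1$. Since $\binom{t-1}2\le t^4/12$, there are positive integers $s$ and $d$ with
\begin{equation}\label{eq:sd}
  (2b-1)s-(b-t+1)d=1\qquad\text{and}\qquad\frac{t^4}4\le s\le\frac{t^4}3.
\end{equation}
Put $w=d-2s$. It follows from~\eqref{eq:sd} that $w=((2t-3)s-1)/(b-t+1)>0$ and that $(t-1)d-bw=s+1$, that is,
\begin{equation}\label{eq:w}
  d-\frac{tw}2=\frac{s+1}{t-1}.
\end{equation}
Moreover, $(2b-1)d\le(2b-1)^2s/\binom{t-1}2\le3t^2s\le t^6$, and so
\begin{equation}\label{eq:exponent}
  \frac sd=\frac{b-t+1}{2b-1}+\frac1{(2b-1)d}\ge\frac12-\frac{t-3/2}{t^2-t-1}+\frac1{t^6}.
\end{equation}

\medskip\noindent\emph{The graph.}
Let $\xi\in(0,1)$ be a small constant depending on $t$, let $q$ be a large prime, and let $N=\lfloor\xi q^s\rfloor$. All implied constants below depend only on $t$, and not on $\xi$. Choose $s$-dimensional subspaces $W_1,\dotsc,W_N$ of $V=\FF_q^d$ independently and uniformly at random. For a fixed subspace $U$,
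\begin{equation}\label{eq:probability}
  \Pr(U\subseteq W_i)\le q^{-(d-s)\dim U}.
\end{equation}
For $I\subseteq[N]$, define a bipartite graph $G_I$ as follows. Its left vertices are the points of $V$. Its right vertices are the pairs $(i,Y)$, where $i\in I$ and $Y$ is a coset of $W_i$; we call $i$ the \emph{index} of this vertex. A point $x$ is adjacent to $(i,Y)$ if $x\in Y$. The graph $G_I$ has at most $2q^d$ vertices and exactly $|I|q^d$ edges. Distinct right vertices with a common neighbor have distinct indices.

A \emph{shape} is a tuple of distinct points of $V$, considered up to the maps $x\mapsto a+\mu x$ with $a\in V$ and $\mu\in\FF_q^*$. For $m\ge2$, the number of shapes with $m$ points and rank $R$ is
\begin{equation}\label{eq:shapes}
  O\bigl(q^{Rd+R(m-1-R)-1}\bigr).
\end{equation}
Indeed, we may move the first point to $0$, choose $R$ of the others to be linearly independent, and choose the rest in their span. The group $\FF_q^*$ acts freely on the resulting tuples, which gives the term $-1$. This term is the source of our gain over the deletion bound.

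As $K_t'$ is connected, a copy of it in $G_{[N]}$ has either all its branch vertices or all its subdividing vertices on the left. In each case we associate with the copy a \emph{witness}, and we bound the expected number of witnesses.

\medskip\noindent\emph{Branch vertices on the left.}
A witness of the first kind consists of a shape $(x_1,\dotsc,x_t)$, a partition of $E(K_t)$ into nonempty matchings $M_1,\dotsc,M_c$, and distinct indices $i_1,\dotsc,i_c$, such that $x_u-x_v\in W_{i_j}$ whenever $uv\in M_j$. This condition does not depend on the tuple chosen to represent the shape. A copy with its branch vertices on the left gives such a witness: group the edges of $K_t$ by the index of their subdividing vertex.

Fix the partition and the numbers $R,r_1,\dotsc,r_c$ from Lemma~\ref{lem:trace}, and put $r=\sum_jr_j$. The points are distinct, so $r\ge c$. By~\eqref{eq:probability} and~\eqref{eq:shapes}, the expected number of witnesses with these data is $O(\xi^cq^{\theta})$, where
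\begin{align*}
  \theta&=Rd+R(t-1-R)-1+cs-(d-s)r\\
        &=Rd-wr-1+R(t-1-R)-s(r-c).
\end{align*}
By Lemma~\ref{lem:trace}, we need only consider $r\ge tR/2$. Then~\eqref{eq:w} gives $Rd-wr\le R(s+1)/(t-1)$, and hence
\[
  \theta\le s-(t-1-R)\Bigl(\frac{s+1}{t-1}-R\Bigr)-s(r-c).
\]
Here $(s+1)/(t-1)>t>R$. As $\theta$ is an integer, we have $\theta\le s-1$ unless $R=t-1$ and $r=c$. In that remaining case, $\theta\le s$ and $c=r\ge b\ge t$. So the expected number of witnesses of the first kind is $O(\xi^tq^s+q^{s-1})$.

\medskip\noindent\emph{Subdividing vertices on the left.}
A witness of the second kind consists of a shape $(x_{uv})$ indexed by $E(K_t)$ and distinct indices $i_1,\dotsc,i_t$, such that for each $u$ the points $x_{uv}$ with $v\ne u$ lie in one coset of $W_{i_u}$. A copy with its subdividing vertices on the left gives such a witness. Its indices are distinct because any two branch vertices have a common neighbor.

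Fix the numbers $\Delta,\nu_1,\dotsc,\nu_t$ from Lemma~\ref{lem:stars}, and put $R=b-1-\Delta$ and $\nu=\sum_u\nu_u$. The expected number of witnesses with these data is $O(\xi^tq^\theta)$, where
\[
  \theta=Rd+R\Delta-1+ts-(d-s)\bigl(t(t-2)-\nu\bigr).
\]
Using $t(t-2)=2b-t$ and~\eqref{eq:sd}, this simplifies to
\[
  \theta=s-\Delta d+R\Delta+(d-s)\nu .
\]
By Lemma~\ref{lem:stars}, $(d-s)\nu\le t(d+w)\Delta/(t+2)$. Together with~\eqref{eq:w}, this gives
\[
  \theta\le s-\Delta\Bigl(\frac{2d-tw}{t+2}-R\Bigr)=s-\Delta\Bigl(\frac{2(s+1)}{(t-1)(t+2)}-R\Bigr).
\]
The last bracket is positive, since $R<b$ and $b(t-1)(t+2)/2=t(t^3-3t+2)/4<s$. Thus $\theta\le s$, and the expected number of witnesses of the second kind is $O(\xi^tq^s)$.

\medskip\noindent\emph{Deletion.}
The expected total number of witnesses is $O(\xi^tq^s+q^{s-1})$. If $\xi$ is small and then $q$ is large, this is at most $N/2$. Fix subspaces for which there are at most $N/2$ witnesses, discard one index from each witness, and let $I$ be the set of remaining indices. A copy of $K_t'$ in $G_I$ would give a witness all of whose indices lie in $I$. So $G_I$ is $K_t'$-free, and it has at least $Nq^d/2$ edges.

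Given a large $n$, Bertrand's postulate provides a prime $q$ with $n/2^{d+1}\le q^d\le n/2$. Adding isolated vertices to $G_I$ shows that $\ex(n,K_t')\ge cn^{1+s/d}$ for some $c=c(t)>0$. After decreasing $c$, this holds for all $n\ge2$, and the theorem follows from~\eqref{eq:exponent}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subdivision}]
The graph $K_3'$ is the $6$-cycle, for which the conjecture is known, so let $t\ge4$. Let $F$ attain the maximum in the definition of $m_2(K_t')$. This maximum exceeds $1$, so $F$ contains a cycle. Deleting a vertex of degree at most one would increase the ratio, so $F$ has minimum degree at least two. Hence $F$ is the subdivision of a graph with $j\ge3$ vertices and $f\le\binom j2$ edges, and
\[
  2-\frac{v_F-2}{e_F-1}=\frac32-\frac{j-3/2}{2f-1}\le\frac32-\frac{j-3/2}{j^2-j-1}.
\]
The right-hand side increases with $j$. So $2-1/m_2(K_t')$ is the lower exponent in~\eqref{eq:known}, and Theorem~\ref{thm:subdivision} gives Conjecture~\ref{conj:sep} for $K_t'$. The bound on $|\cF_n(K_t')|$ now follows from~\cite[Theorem~5]{FMS}.
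\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The exceptional set in Theorem~\ref{thm:AP} comes only from Lemma~\ref{lem:good}. By Theorem~\ref{thm:technical}, Question~\ref{q:CE} would have a positive answer for all $n$ if~\eqref{eq:growth} always held with $\rho=(1+o(1))r_k(n)/n$. We cannot rule out that the density $r_k(n)/n$ occasionally drops by a constant factor while $n$ grows by a factor of $\log^2n$.

The construction in Section~\ref{sec:construction} cannot prove Conjecture~\ref{conj:sep} in general. If $W_i\ne W_j$, then the cosets of these two subspaces already contain a subdivision of $K_{q,q}$. So the method says nothing about subdivisions of complete bipartite graphs. It also relies on $s<d/2$, and thus gives only exponents below $3/2$. In particular, we have no improvement of the deletion bound for $K_{t,t}$ when $t$ is large, which seems to us the central case of the conjecture.

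\end{document}
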